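\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Rea}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Free spaces and excluded minors]{Lipschitz free spaces over graphs with an excluded minor have cotype 2}
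\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lipschitz free space over a weighted graph with no $K_m$ minor has cotype $2$ and satisfies Grothendieck's theorem, with constants that depend only on $m$. Hence the free spaces over a minor-closed class of graphs have uniformly finite cotype exactly when the class omits some graph. The case of planar graphs contains a positive answer to Bourgain's question of whether the dual of the space of Lipschitz functions on the square has finite cotype. The proof lifts Hilbert space valued Lipschitz maps to $L_\infty$ by localizing them with partitions of unity.
\end{abstract}

\maketitle

\section{Introduction}\noindent
The Lipschitz free space $\F(M)$ over a metric space $M$, also called its transportation cost space, is a quotient of an $\ell_1$-space. One of the oldest problems about these spaces is to decide when they retain the finite cotype of $\ell_1$. It goes back to Bourgain \cite{Bou86}, who showed that $\F(\ell_1)$ has no finite cotype and asked about the Euclidean square. His question amounts to asking whether some finite metric spaces need arbitrarily large distortion to embed in the planar earthmover metric. Andoni, Naor and Neiman \cite{ANN} discuss it at length and record it as open.

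Embeddings into $L_1$ cannot settle the matter, since $\F(\Rea^2)$ admits none \cite{NS}; see \cite{GO} for recent distortion bounds. Ostrovska and Ostrovskii \cite{OO} excluded isometric copies of $\ell_\infty^5$ for planar grids. Free spaces over snowflakes have finite cotype \cite{Snow}. The result closest to ours is due to Dilworth, Kutzarova, Ostrovskii and Speckhofer \cite{DKOS}, who proved that the free spaces over the diamond graphs have cotype $2$.

Grids and diamonds both exclude a fixed minor. We prove that this alone is enough, whatever the edge lengths are, and so solve the cotype problem for all minor-closed classes of graphs. Our main results are the following.
\begin{enumerate}[label={$\bullet$},leftmargin=*]
\item If $G$ is a weighted graph with no $K_m$ minor, then $\F(G)$ has cotype $2$ and every operator from $\F(G)$ into $\ell_2$ is absolutely summing. The constants depend only on $m$ (see Theorem~\ref{thm:minor} and Corollary~\ref{cor:spaces}).
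\item For a minor-closed class of graphs, each of these two properties holds uniformly if and only if the class omits some graph (see Corollary~\ref{cor:dichotomy}).
\item The two properties hold for the plane, and for closed Riemannian surfaces with constants that depend only on the genus (see Corollary~\ref{cor:plane}).
\end{enumerate}

One step of our proof uses the method of Albiac, Ansorena, C\'uth and Doucha \cite{AACD}, which builds on work of Kalton \cite{Kal}. They localize a free space by a Lipschitz partition of unity in the logarithm of the distance to a point, and by a Whitney partition when the point is replaced by a set. They use this to identify isomorphism classes and do not consider cotype. We apply the first of these localizations to a lifting problem: in Theorem~\ref{thm:annuli} the decomposition into annuli allows us to delete a set of vertices. In Section~\ref{sec:planar} we iterate Whitney partitions, adapted at each step to an electrical network. Errors must not accumulate over the generations, and this is ensured by the stopping time argument of Lemma~\ref{lem:stop}. The same lemma gives stability under clique sums.

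Several other ideas are borrowed. Truncation after a change of density is the scheme behind Bourgain's theorem on $L^1/H^1$ \cite{Bou84}. Encoding a planar network by a convex function is the classical construction of Maxwell, Cremona and Tutte, which we use in its smooth form. Our local estimates use the partial Legendre transform from the theory of the Monge--Amp\`ere equation, and Caccioppoli's inequality. The order of the reductions in Section~\ref{sec:minor} follows the work of Lee and Sidiropoulos \cite{LS} on embeddings into $L_1$.

\section{Notation and preliminaries}\noindent
All Banach spaces are real and all graphs are finite. We refer to \cite{DJT} for cotype and summing operators, and to \cite{Die} for minors and tree decompositions. A \emph{weighted graph} is a connected graph $G=(V,E)$ with lengths $\ell(e)>0$ and the shortest path metric on $V$. We orient the edges and put $df(uv)=f(v)-f(u)$. For $F\in\Rea^E$ define $\partial F$ by $\langle f,\partial F\rangle=\sum_eF(e)\,df(e)$. Linear programming duality gives, for all lengths $\ell\ge0$ and all $\mu$ in the range of $\partial$,
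\begin{equation}\label{eq:LP}
\max\{\langle f,\mu\rangle\colon |df|\le\ell\}=\min\Big\{\sum_e\ell(e)|F(e)|\colon\partial F=\mu\Big\}.
\end{equation}
For a weighted graph this number is the norm of $\mu$ in $\F(G)$.

\subsection{The lifting constant}
Let $\eps$ be uniformly distributed on $\{-1,1\}^n$, let $L_\infty$ be the space of functions of $\eps$, and define $Q\colon L_\infty\to\ell_2^n$ by $Qg=\EE[g(\eps)\eps]$. We have $|Qg|^2\le\EE g^2$. By Khintchine's inequality and duality, every $x\in\ell_2^n$ has a preimage $x^\sharp$ with $\|x^\sharp\|_\infty\le2|x|$.

\begin{Definition}
A \emph{lifting} of $\Phi\colon V\to\ell_2^n$ is a map $g\colon V\to L_\infty$ with $Q\circ g=\Phi$. We denote by $\lambda(G)$ the least $\lambda$ such that, for every $n$, every $\Phi$ has a lifting with $\|dg(e)\|_\infty\le\lambda|d\Phi(e)|$ for all $e\in E$.
\end{Definition}

The constant $\lambda(G)$ does not increase on passing to a subgraph, and it is the maximum of the constants of the components. Lifting an orthonormal basis of the span of $\Phi(V)$ gives $\lambda(K_m)\le2\sqrt m$. For connected $G$, we have $\lambda(G)\le\lambda$ if and only if, for all choices of lengths, every $1$-Lipschitz $\Phi$ has a $\lambda$-Lipschitz lifting. For the nontrivial implication take the lengths $|d\Phi|+\eta$ and let $\eta\to0$.

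\begin{Lemma}\label{lem:dual}
Let $\Phi$ range over all maps $V\to\ell_2^n$, and $F$ over all families $F_\eps\in\Rea^E$ with $\partial F_\eps=\sum_j\eps_j\mu_j$ for some $\mu_1,\dots,\mu_n$. Put $\Delta=\EE|F_\eps|$. The following are equivalent.
\begin{enumerate}[label={(\roman*)},leftmargin=*,widest=iii]
\item $\lambda(G)\le\lambda$.
\item $\sum_j\langle\Phi_j,\mu_j\rangle\le\lambda\sum_e|d\Phi|\Delta$ for all $n$, $\Phi$ and $F$.
\item $\sum_j\langle\Phi_j,\mu_j\rangle\le\lambda(\sum_ew|d\Phi|^2)^{1/2}(\sum_e\Delta^2/w)^{1/2}$ for all $n$, $\Phi$, $F$ and all $w\colon E\to(0,\infty)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For any $g\colon V\to L_\infty$ we have
\begin{equation}\label{eq:pair}
\sum_j\langle(Qg)_j,\mu_j\rangle=\EE\sum_eF_\eps(e)\,dg(e)(\eps)\le\sum_e\|dg(e)\|_\infty\Delta(e),
\end{equation}
so (i) implies (ii). Conversely, fix $\Phi$ and put $\ell=|d\Phi|$. Modulo locally constant maps, the set $\{Qg\colon\|dg\|_\infty\le\lambda\ell\}$ is compact and convex. By \eqref{eq:LP} its support function at $(\mu_j)$ is $\lambda\sum_e\ell\Delta$ for a suitable $F$. So (ii) shows that it contains $\Phi$. Finally, (ii) implies (iii) by the Cauchy--Schwarz inequality. For the converse take $w=(\Delta+\eta)/(|d\Phi|+\eta)$ and let $\eta\to0$.
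\end{proof}

\subsection{Graphs with an excluded minor}
We say that $G$ is \emph{$k$-almost embeddable} if the deletion of at most $k$ vertices, the \emph{apices}, leaves a graph $G_0\cup G_1\cup\dots\cup G_k$ of the following form. The graph $G_0$ is embedded in a surface of Euler genus at most $k$. The \emph{vortices} $G_1,\dots,G_k$ are disjoint and possibly empty. To them correspond disjoint closed discs, and the $i$th disc meets $G_0$ exactly in the vertices $u_1,\dots,u_r$ common to $G_0$ and $G_i$, which lie in this order on its boundary. Moreover, $G_i$ has a path decomposition $(B_1,\dots,B_r)$ with $u_j\in B_j$ and $|B_j|\le k+1$.

We will use three known results.
\begin{enumerate}[label={(F.\arabic*)},leftmargin=*]
\item\label{F:RS} For every $m$ there is $k$ such that every graph with no $K_m$ minor has a tree decomposition with $k$-almost embeddable torsos \cite{RS}, \cite[Chapter 12]{Die}. The $k$-almost embeddable graphs exclude a complete minor that depends only on $k$ \cite{JW}.
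\item\label{F:ret} If $G$ is a weighted graph with no $K_m$ minor and $\emptyset\ne T\subset V$, there is a random retraction $r\colon V\to T$ with connected fibres such that $\EE\,d(r(u),r(v))\le C(m)\,d(u,v)$ for all $u,v$. This is the connected $0$-extension theorem of \cite{EGK}, combined with \cite{KPR}.
\item\label{F:tw} The treewidth of a connected graph is bounded by a function of its Euler genus and its unweighted diameter \cite{Epp}.
\end{enumerate}
Taking $\EE f\circ r$ in \ref{F:ret} gives a theorem of Lee and Naor \cite{LN}: an $L$-Lipschitz map $f$ from $T$ into a Banach space has a $C(m)L$-Lipschitz extension to $V$.

\section{General techniques}\noindent
In this section we prove that bounds on $\lambda$ survive clique sums and the deletion of suitable sets of vertices. We begin with a stopping time lemma for martingales whose state space has bounded dimension.

Let $\TT$ be a rooted tree with generations $\TT_0,\TT_1,\dots$, in which every node has a nonempty countable set of children. Each node $I$ carries a Euclidean space $H_I$ of dimension at most $k$. For each child $J$ of $I$ there is a linear map $R_J\colon H_I\to H_J$, and $\sum_J|R_Ja|^2=|a|^2$. Thus the Hilbert sums $\VV_j=\bigoplus_{I\in\TT_j}H_I$ form an increasing sequence. We write $R$ for any composition of the maps $R_J$.

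Suppose we are given numbers $x_S\ge0$ with $X=\sum_Sx_S^2<\infty$. Suppose also that for the nodes $I$ lying $i\ge1$ generations below $S$ we are given numbers $r_{S,I}\ge0$ with $\sum_Ir_{S,I}^2\le4^{-i}x_S^2$. An \emph{atom} at $S\in\TT_j$ is a sequence $d_{S,i}\in\VV_{j+i}\ominus\VV_{j+i-1}$, $i\ge1$, supported on the descendants of $S$, with $|d_{S,i}(I)|\le r_{S,I}$. For a positive operator $P$ let $K(P)$ be the image of the unit ball under $P^{1/2}$.

\begin{Lemma}\label{lem:stop}
There are positive semidefinite operators $P_I$ on $H_I$, with $\sum_{I\in\TT_j}\tr P_I\le2kX$ for all $j$, which have the following property. For every $\Lambda\ge1$ and every choice of an atom at each node, there is $\RR\subset\TT$ such that
\[
\sum_{S\in\RR}x_S^2\le C(k)\Lambda^{-2}X
\]
and, for all $j$ and $I\in\TT_j$, the component $a_I$ of
\[
\sum_{l<j}\ \sum_{S\in\TT_l\setminus\RR}\ \sum_{i\le j-l}d_{S,i}\in\VV_j
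\]
belongs to $3\Lambda K(P_I)$.
\end{Lemma}
\begin{proof}
Put $P^-=0$ at the root. For a child $J$ of $I$ define recursively
\[
P_I=P_I^-+x_I^2\Id,\qquad P_J^-=R_JP_IR_J^*+\sum_S2^ir_{S,J}^2\Id,
\]
where $S$ runs over the strict ancestors of $J$ and $i$ is the distance from $S$ to $J$. The trace bound follows from $\sum_JR_J^*R_J=\Id$. We define $\RR$ recursively too: $I\in\RR$ if and only if $a_I\notin\Lambda K(P_I)$.

The root is not in $\RR$. If $I\in\RR$, let $S_0$ be its last ancestor outside $\RR$. Then $a_I-Ra_{S_0}$ is a sum of terms $Rd_{S,i}(J)$, where $S$ is $S_0$ or an ancestor of it, and $J$ lies strictly below $S_0$ on the path to $I$. The sum of $2^{-i}$ over these pairs is at most $2$. By the Cauchy--Schwarz inequality,
\[
|\langle a_I-Ra_{S_0},v\rangle|\le\sum r_{S,J}|R^*v|\le\sqrt2\,\langle P_Iv,v\rangle^{1/2},\quad v\in H_I.
\]
Hence $a_I\in3\Lambda K(P_I)$.

To estimate $\RR$ we use the potential
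\[
D(a,P)=\Lambda^{-2}\int_0^{\Lambda^2}\dist\big(a,\sqrt\tau K(P)\big)^2\,d\tau .
\]
Write $a_J=R_Ja_I+z_J$ for the children $J$ of $I$. The vector $(z_J)_J$ is orthogonal to $H_I$, and $R_JK(P_I)\subset K(P_J^-)$. Therefore
\begin{equation}\label{eq:pot}
\sum_JD(a_J,P_J^-)\le D(a_I,P_I)+\sum_J|z_J|^2.
\end{equation}
Since $\|d_{S,i}\|\le2^{-i}x_S$, Young's inequality shows that the sum of $|z_J|^2$ over the whole tree is at most $X$. We claim that
\begin{equation}\label{eq:drop}
D(a_I,P_I^-)-D(a_I,P_I)\ge c(k)\Lambda^2x_I^2,\quad I\in\RR.
\end{equation}
The difference is nonnegative at all nodes and $D=0$ at the root. So summing \eqref{eq:pot} and \eqref{eq:drop} will finish the proof.

We may assume $x_I>0$. Let $p_i>0$ be the eigenvalues of $P_I$ and $a_i$ the corresponding coordinates of $a_I$. Lagrange duality gives
\[
\dist\big(a_I,\sqrt\tau K(P_I)\big)^2=\sup_{\zeta>0}\Big(\sum_i\frac{\zeta a_i^2}{p_i+\zeta}-\zeta\tau\Big),
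\]
and likewise for $P_I^-$ with $p_i-x_I^2$ in place of $p_i$. For $0<\tau\le\Lambda^2$ we have $\sum a_i^2/p_i>\tau$. So the supremum is attained at the $\zeta$ for which the numbers $u_i=a_i^2p_i/(p_i+\zeta)^2$ add up to $\tau$. Using this $\zeta$ for $P_I^-$, we see that the two squared distances differ by at least $x_I^2\sum u_i\zeta/p_i$.

Put $\beta=2^{-k}/(12k)$ and suppose that $\sum u_i\zeta/p_i<\beta^2\Lambda^2$. For each $i$, either $u_i<\beta\Lambda^2$ or $\zeta/p_i<\beta$. In the second case $|u_i-a_i^2/p_i|\le3\beta\Lambda^2$. Thus $\tau$ is within $3k\beta\Lambda^2$ of one of the at most $2^k$ subset sums of the numbers $a_i^2/p_i$. Such $\tau$ form a set of measure at most $\Lambda^2/2$, and \eqref{eq:drop} follows.
\end{proof}

\begin{Theorem}\label{thm:sums}
Suppose that $G$ has a tree decomposition whose adhesion sets have at most $k$ elements and whose torsos have lifting constant at most $\lambda$, where $\lambda\ge1$. Then $\lambda(G)\le C(k)\lambda^2$.
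\end{Theorem}
\begin{proof}
We check Lemma~\ref{lem:dual}(iii). Fix $w$ and $F$, and give $\Rea^E$ the norm $\|z\|^2=\sum wz^2$. Let $\Phi$ be a potential of $(\mu_j)$, that is, $\langle f,\mu_j\rangle=\langle df,d\Phi_j\rangle$ for all $f$. It suffices to prove that $\|d\Phi\|\le C\lambda^2(\sum\Delta^2/w)^{1/2}$.

Root the tree. For a node $t$, let $A_t$ be the intersection of its bag with the bag of its parent, with $A_t=\emptyset$ at the root. Let $V_t$ be the union of the bags of $t$ and its descendants. Assign each edge to the highest bag containing both ends, and let $E_t$ be the set of edges assigned to $t$ or its descendants. Let $D_t\subset\Rea^{E_t}$ be the space of gradients of functions supported on $V_t\setminus A_t$. Let $H_t$ be its orthogonal complement in the space of all gradients on $E_t$.

The space $H_t$ consists of the gradients of the extensions of least energy of functions $f$ on $A_t$, so $\dim H_t\le k$. This least energy has the form
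\begin{equation}\label{eq:kron}
\sum_{u,v\in A_t}c_{uv}(f(u)-f(v))^2,\qquad c_{uv}\ge0,
\end{equation}
as one sees by eliminating the other vertices one at a time.

Write $d\Phi=\sum_td\Phi_t$, where $\Phi_t$ is supported on $V_t\setminus A_t$ and the coordinates of $d\Phi_t$ lie in $D_t'=D_t\ominus\bigoplus D_{t'}$. Here $t'$ runs over the children of $t$. The spaces $D'_t$ are mutually orthogonal. Lift $\Phi_t$ on the torso of $t$. As $A_t$ is a clique of the torso, the lifting is constant there, and we may take it to vanish there. Extend it linearly with least energy into each $V_{t'}$, and by zero elsewhere. We obtain $g_t$ with $Q\,dg_t=d\Phi_t$ and $dg_t(\eps)\in D_t'$. By \eqref{eq:kron},
\[
\|dg_t(\eps)|_J\|\le\lambda\|d\Phi_t|_J\|
\]
whenever $J$ is one of the sets $E_{t'}$ or a single edge assigned to $t$.

Apply Lemma~\ref{lem:stop} to the following tree. The children of $t$ are the nodes $t'$ and the edges assigned to $t$. Each edge carries its one-dimensional space, the maps $R$ are restrictions, and leaves are continued by constant chains. Take $x_t=2\lambda\|d\Phi_t\|$ and $r_{t,J}=\lambda\|d\Phi_t|_J\|$ for the children $J$ of $t$, and let all the other data be zero. For each $\eps$, the vector $dg_t(\eps)$ is an atom with a single term, and we obtain a set $\RR(\eps)$. Put $g(\eps)=\sum_{t\notin\RR(\eps)}g_t(\eps)$. If $\Lambda$ is a large multiple of $\lambda$, then
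\[
\|d\Phi-Q\,dg\|^2\le\EE\sum_{t\in\RR(\eps)}x_t^2\le\tfrac14\|d\Phi\|^2.
\]
The operators $P_I$ do not depend on $\eps$, so $\sum_ew\|dg\|_\infty^2\le C\lambda^4\|d\Phi\|^2$. Now \eqref{eq:pair} gives
\[
\tfrac12\|d\Phi\|^2\le\langle Q\,dg,d\Phi\rangle\le C\lambda^2\|d\Phi\|\Big(\sum\Delta^2/w\Big)^{1/2}.\qedhere
\]
\end{proof}

Since $\lambda(K_m)<\infty$, the theorem shows in particular that $\lambda(G)$ is bounded in terms of the treewidth of $G$. The next result adapts to liftings the decomposition into annuli of \cite[Section 3]{AACD}.

\begin{Theorem}\label{thm:annuli}
Let $G$ be a weighted graph with no $K_m$ minor, let $\emptyset\ne A\subset V$, and let $\Phi\colon V\to\ell_2^n$ be $1$-Lipschitz. Suppose that $\Phi|_A$ has a lifting which is $L$-Lipschitz for the metric of $G$, where $L\ge1$. Then $\Phi$ has a $C(m)L(1+\lambda(G-A))$-Lipschitz lifting.
\end{Theorem}
\begin{proof}
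Extend the given lifting to $V$ by \ref{F:ret} and subtract its image under $Q$ from $\Phi$. At the cost of a factor $C(m)L$, we may thus assume that $\Phi=0$ on $A$. Then $|\Phi|\le\rho:=d(\cdot,A)$. Put $\lambda=1+\lambda(G-A)$.

Consider a component $G'$ of $G-A$ with its own path metric, and let $g'$ be a $\lambda$-Lipschitz lifting of $\Phi$ on $G'$. For $j\in\mathbb Z$ let $N_j$ be a maximal $2^j$-separated subset of the annulus $U_j=\{x\in G'\colon2^{j-1}\le\rho(x)\le2^{j+1}\}$. The map $y\mapsto g'(y)-\Phi(y)^\sharp$ from $N_j$ into $\ker Q$ is $(\lambda+8)$-Lipschitz. Extend it to a map from $G'$ into $\ker Q$ and subtract the extension from $g'$. The result is a $C\lambda$-Lipschitz lifting $g_j$ with $\|g_j\|_\infty\le C\lambda2^j$ on $U_j$.

Let $\psi_j(u)=(1-|\log_2u-j|)_+$ and $g=\sum_j\psi_j(\rho)g_j$. This is a lifting on $G'$. Each $\psi_j(\rho)$ is $C2^{-j}$-Lipschitz and supported in $U_j$, and at most two of them are nonzero at any point. Hence $g$ is $C\lambda$-Lipschitz on $G'$ and $\|g\|_\infty\le C\lambda\rho$. Do this in each component and put $g=0$ on $A$. An edge from $x$ to $A$ has length at least $\rho(x)$, so $g$ is $C\lambda$-Lipschitz on $G$.
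\end{proof}

\section{Applications to planar graphs}\label{sec:planar}\noindent
This section is devoted to the following theorem. Throughout, $C$ and $c$ denote positive absolute constants.

\begin{Theorem}\label{thm:planar}
Every planar graph $G$ satisfies $\lambda(G)\le C$.
\end{Theorem}

\subsection{Harmonic coordinates}
Let $\psi$ be a smooth function on $\Rea^2$ whose Hessian is bounded below by a positive multiple of the identity. Writing $x=(t,y)$, put
\[
W=\begin{pmatrix}\psi_{yy}&-\psi_{ty}\\-\psi_{ty}&\psi_{tt}\end{pmatrix},\quad
|v|_W^2=v\cdot Wv,\quad \En(f;U)=\int_U|\nabla f|_W^2,
\]
and $\En(f)=\En(f;\Rea^2)$. The columns of $W$ are divergence free, so $\LL f=\dv(W\nabla f)$ vanishes for affine $f$. An affine change of variables turns $\En$ into a form of the same kind.

\begin{Proposition}\label{prop:smooth}
Let $F_\eps$ be smooth compactly supported vector fields with $-\dv F_\eps=\sum_j\eps_j\xi_j$. For $\Phi_1,\dots,\Phi_n\in C_c^\infty(\Rea^2)$,
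\[
\sum_j\int\Phi_j\xi_j\le C\Big(\sum_j\En(\Phi_j)\Big)^{1/2}\Big(\int\big(\EE|F_\eps|_{W^{-1}}\big)^2\Big)^{1/2}.
\]
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm:planar} from Proposition~\ref{prop:smooth}]
We check Lemma~\ref{lem:dual}(ii). Draw $G$ with straight edges and extend $\Phi$ to a smooth compactly supported map. We take it constant near each vertex. Near an edge $uv$ we let it depend only on the coordinate along the edge, and run monotonically through the segment $[\Phi(u),\Phi(v)]$. View $F_\eps$ as a vector measure on the edges and mollify it at a small scale. Then the two sums in (ii) become $\sum_j\int\Phi_j\xi_j$ and $\int|D\Phi|\Delta$, where $|D\Phi|$ is the Hilbert--Schmidt norm and $\Delta=\EE|F_\eps|$.

Choose a smooth $w>0$ within a factor $2$ of $(\Delta+\eta)/(|D\Phi|+\eta)$, and an open disc containing all the supports. Let $U$ solve $\dv(w\nabla U)=0$ in the disc, with the identity as boundary values. For smooth positive $w$ such a map is a diffeomorphism of the disc onto itself \cite{BMN}, \cite[Section 4]{AN}.

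In the coordinates $U$, the form $\int w|\nabla f|^2$ becomes $\int|\nabla f|_W^2$ for a smooth positive definite matrix $W$. The new coordinates solve the equation, so $W$ has divergence free columns. Being symmetric, it comes from a convex function $\psi$ as above. We modify $\psi$ outside a smaller disc containing the images of the supports, so that it is defined on the plane with Hessian bounded below. Push $F_\eps$ and $\xi_j$ forward as measures. Proposition~\ref{prop:smooth} then reads
\[
\sum_j\int\Phi_j\xi_j\le C\Big(\int w|D\Phi|^2\Big)^{1/2}\Big(\int\Delta^2/w\Big)^{1/2},
\]
and it remains to let $\eta\to0$.
\end{proof}

\subsection{A local Poincar\'e inequality}
We have no bound on the ellipticity of $W$. The next lemma makes up for this by cutting the unit disc $B$ along straight bands.

\begin{Lemma}\label{lem:bands}
There is an absolute constant $A'$ with the following property. After an orthogonal change of coordinates, there are $K\ge0$ affine functions $\ell_1,\dots,\ell_K$, increasing in $y$, such that the bands $\{|t|\le2,\ |\ell_k|\le2\}$ are disjoint and ordered from bottom to top, and such that the following holds. Put
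\[
Z_k=B\cap\{\ell_k>-1\}\cap\{\ell_{k+1}<1\},\qquad \omega_k=|\nabla\ell_k|_W^2\,1_{\{|\ell_k|<1\}},
\]
omitting all terms that involve $\ell_0$ or $\ell_{K+1}$.
\begin{enumerate}[label={(\alph*)},leftmargin=*]
\item For $f\in H^1(A'B)$ there are numbers $c_0,\dots,c_K$ with
\[
\sum_k\int_{Z_k}|f-c_k|^2(\tr W+\omega_k+\omega_{k+1})\le C\En(f;A'B).
\]
\item If $f\in H^1_0(B)$, then $\sum_k\int f^2\omega_k\le C\En(f)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We may assume that $f$ is smooth. Put $p=\psi_t$ and $s=\psi_y$. Each of $(t,s)$, $(p,y)$ and $(p,s)$ is a global coordinate system. A computation gives
\begin{gather*}
W\nabla p=(\det W,0),\qquad W\nabla s=(0,\det W),\\
|\nabla t|_W^2\,dx=dt\,ds,\qquad \det W\,dx=dp\,ds.
\end{gather*}
Moreover, $|\nabla f|_W^2\,dx$ dominates $(\partial_tf)^2dt\,ds$, with the derivative taken at constant $s$. It also dominates $(\partial_yf)^2dy\,dp$, with the derivative taken at constant $p$.

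The \emph{flux line} $s$ is the level curve $y=Y(t,s)$, $|t|\le6$, of $\psi_y$. The function $\Gamma(t,s)=\min_y(\psi(t,y)-sy)$ is strictly convex in $t$, with $\Gamma_t=p$ and $\Gamma_s=-Y$. Put
\[
h(s)=\Gamma(6,s)+\Gamma(-6,s)-2\Gamma(0,s)>0.
\]
To \emph{normalize at} a flux line is to subtract an affine function from $\psi$ so that this line has $s=0$ and $\Gamma(\pm6,0)=0$. Then
\begin{equation}\label{eq:norm}
-h(0)\le\Gamma(t,0)\le-\tfrac12h(0)(1-|t|/6),
\end{equation}
and $\psi\le0$ on the convex hull of the line. In particular, $p$ varies by at most $h(s)$ on the part $|t|\le3$ of any flux line $s$. For an interval $I$ put
\[
\Sigma_I=\{|t|\le6,\ s\in I\},\qquad \NN(f;I)=\En(f;\Sigma_I)+\int_{\Sigma_I}f^2\,dt\,ds .
\]
Note that $\int_I\sup_{|t|\le6}f^2\,ds\le C\NN(f;I)$.

\smallskip\noindent\emph{Step 1: flux lines that stay near $B$.}
Subtract the tangent plane at $0$. Choose the axes so that $\psi(6,0)+\psi(-6,0)$ is minimal among all directions, and scale $\psi$ so that this sum is $1$. After a reflection, $\psi(0,6)\ge1/2$. The tangent plane at $(0,6)$ has $y$-slope at least $1/12$ and is at most $1$ at $(\pm6,0)$. Hence $\psi\ge y/12-2$ for $|t|\le6$ and $y\ge12$. Since $\psi\ge0$ and $\psi(t,0)\le1$, it follows that $|Y|\le72$ and $h\le8$ for $1/48\le s\le1/24$.

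Put $A=720$ and define $s_-<s_+$ by $\max_tY(t,s_+)=A$ and $\min_tY(t,s_-)=-A$. On $[s_-,s_+]$ we have $|Y|\le A$, so $h$ is $4A$-Lipschitz there. Consequently
\begin{equation}\label{eq:range}
h(s_\pm)\le C(s_+-s_-),\qquad Y(\cdot,s_+)\ge-72,\qquad Y(\cdot,s_-)\le72 .
\end{equation}

\smallskip\noindent\emph{Step 2: thin slices.}
Let $r(s,a)$ be the largest vertical distance from the flux lines in $[s-a,s+a]$ to the chord joining the ends of the flux line $s$. The equation $a\,r(s,a)=32h(s)$ defines a continuous function $a(s)>0$. We claim that
\begin{equation}\label{eq:slice}
\inf_c\NN(f-c;I)\le C\En(f;\Sigma_I)
\end{equation}
for $I=[s-a,s+a]$ with $a\le a(s)/3200$.

Shear the plane so that the chord is $y=0$, and normalize at $s$. Write $h=h(s)$ and $r=r(s,a)$. Then $|\Gamma(t,s')-\Gamma(t,0)|\le ar\le h/100$ for $s'\in I$. By \eqref{eq:norm}, every value $|p|\le h/60$ is taken on every flux line $s'\in I$. Let $c(s')$ be the mean of $f$, with respect to $dp$, over this part of the line. On the line, $|f-c(s')|^2\le12\int(\partial_tf)^2dt$. Along a curve of constant $p$, the coordinate $y$ is monotone and varies by at most $2r$. So $|c(s')-c(s'')|^2\le60rh^{-1}\En(f;\Sigma_I)$. These two estimates give \eqref{eq:slice}.

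\smallskip\noindent\emph{Step 3: choice of the flux lines.}
Consider the open intervals $I(s)=(s-10a(s),s+10a(s))$ that are contained in $[s_-,s_+]$. Repeatedly choose a shortest one that is disjoint from those already chosen. The process stops, and gives centres $s_1<\dots<s_K$. Put $a_k=a(s_k)$ and
\[
J_k=[s_k-7a_k,\ s_{k+1}+7a_{k+1}],\quad 0\le k\le K,
\]
where $s_0=s_-$, $s_{K+1}=s_+$ and $a_0=a_{K+1}=0$. No point lies in more than two of these intervals.

Let $s\in J_k$. Either $I(s)$ leaves $[s_-,s_+]$, or it meets a chosen interval that is not longer. In both cases $\dist(s,\partial J_k)\le27a(s)$. Hence \eqref{eq:slice} applies to a chain of intervals $(I_i)_{i\in\mathbb Z}$ covering the interior of $J_k$, whose lengths decrease geometrically with $|i|$ at a small absolute rate, and in which consecutive intervals overlap in about half their length. Let $m_i$ be the mean of $f$ on $\Sigma_{I_i}$ with respect to $dt\,ds$. Then $|I_i||m_i-m_{i+1}|^2\le C\En(f;\Sigma_{I_i\cup I_{i+1}})$. Hardy's inequality for geometric weights gives, with $c_k=m_0$,
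\begin{equation}\label{eq:stretch}
\NN(f-c_k;J_k)\le C\En(f;\Sigma_{J_k}).
\end{equation}

\smallskip\noindent\emph{Step 4: the bands.}
Let $0\le\eta\le1$ be a Lipschitz function of $s$, and let $\ell$ be affine with $\ell_y>0$. Suppose that $|\ell|\le M$ on $\Omega=\{|t|<3,\ \eta>0,\ \ell<M_1\}$, where $0<M_1\le M$. Take a cutoff $\theta(t)$ supported in $(-3,3)$ and equal to $1$ on $[-2,2]$, and put $b=-\theta^2\eta^2(M_1-\ell)_+\nabla\ell$. On $\Omega$,
\[
\dv(Wb)=\theta^2\eta^2|\nabla\ell|_W^2-2(M_1-\ell)\big(\theta\theta'\eta^2\,\nabla t\cdot W\nabla\ell+\theta^2\eta\eta'\ell_y\det W\big).
\]
Multiply by $f^2$, integrate by parts and absorb the mixed terms. This gives
\begin{multline}\label{eq:drain}
\int_{\Omega\cap\{|t|\le2\}}\eta^2f^2|\nabla\ell|_W^2\le C_M\Big(\En(f;\Omega)+\int_\Omega f^2\,dt\,ds\\
+\ell_y\int|\eta'(s)|\,h(s)\sup_{|t|\le3}f^2\,ds\Big).
\end{multline}

Fix $1\le k\le K$. Shear and normalize at $s_k$ as in Step 2, and rescale $y$ and $\psi$ so that $a_k=r(s_k,a_k)=1$. Then $h(0)=1/32$. Up to a reflection, $Y(t_1,s')=1$ for some $t_1$ and some $|s'|\le1$. Thus $\psi(t_1,1)\le\psi(t_1,0)+s'\le1$. Since $\psi\le0$ on the chord, convexity gives $\psi(t,1/4)\le1/4$ for $|t|\le3$. Also $\psi\ge-1/32$ for $|t|\le6$. Taking difference quotients in $y$, we get
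\[
-1/2\le s\le3\quad\text{for }|t|\le3,\ 1/16\le y\le1/8.
\]
Let $\ell_k=64y-6$, with the sign changed if we had to reflect. In the original variables, $|s-s_k|\le3a_k$ on the $k$th band. So the bands are disjoint and ordered, and
\begin{equation}\label{eq:fluxZ}
s_k-3a_k\le s\le s_{k+1}+3a_{k+1}\quad\text{on }Z_k,
\end{equation}
where the lower bound is omitted for $k=0$ and the upper bound for $k=K$.

In the normalized variables, apply \eqref{eq:drain} with $\ell=64y-6$, $M_1=2$, and $\eta$ rising linearly from $0$ at $s=-1$ to $1$ at $s=-1/2$. On $\Omega$ we have $\ell\ge-70$ and $-1\le s\le3$. Also $h\le5$ where $\eta'\ne0$. Therefore
\begin{equation}\label{eq:band}
\int_Bf^2\omega_k\le C\NN(f;[s_k-3a_k,s_k+3a_k]).
\end{equation}
These intervals are disjoint. If $f$ is supported in $B$, then $\NN(f;I)\le C\En(f;\Sigma_I)$. This proves (b).

\smallskip\noindent\emph{Step 5: the extreme flux lines.}
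For $1\le k\le K$ we have $h(s_k)\le Aa_k$. So by \eqref{eq:range} and the Lipschitz bound on $h$, there is an absolute $0<\alpha\le1/(100A)$ such that $I_+=[s_+-4\alpha h(s_+),s_+]$ lies in $J_K$. We claim that, with $T=B\cap\{s\ge\min I_+\}$,
\begin{equation}\label{eq:outer}
\int_Tf^2\tr W\le C\En(f;A'B)+C\NN(f;I_+).
\end{equation}

Assume $T\ne\emptyset$. Normalize at $s_+$, without shearing, and scale $\psi$ so that $h(0)=1$. The flux line $0$ reaches height $A$ and its ends have height at least $-72$. So above each $|t|\le1$ there is a point of height at least $144$ at which $\psi\le0$. Also $\Gamma(t,0)\le-5/12$. By convexity in $y$, we get $\psi\le-1/4$ at the points of $T$ with $s\ge0$. The same bound holds at the other points of $T$, because $|\Gamma_s|\le A$. Compare the tangent plane at a point of $T$ with $\psi$ at that high point and at the two ends of the flux line. Since $\psi\ge-1$ on $T$, this shows that $|\nabla\psi|\le C$ on $T$.

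Put $\phi=\psi+2\alpha(y+2A)$. Then $\phi\le-1/8$ on $T$. From $\Gamma(\pm6,-2\alpha)\ge-2\alpha A$ we get $\phi>0$ for $t=\pm6$. From $\Gamma(t,0)\ge-1$ and $\Gamma(t,-4\alpha)\ge-1-4\alpha A$ we get $\phi\ge2\alpha|y|-1$ for $|t|\le6$. So the convex set $U=\{\phi<0\}$ lies in $\{|t|<6,\ |y|<1/(2\alpha)\}$. We take $A'$ so large that $A'B$ contains this rectangle and $\Sigma_{[s_-,s_+]}$.

For a small absolute $\beta>0$ put, on $U$,
\[
\rho_0=\beta|x|^2-\phi-\tfrac1{16},\quad\rho=(\rho_0)_+,\quad z=\nabla\rho_0,\quad m=\max\{|z|,\alpha\}.
\]
Then $\rho\le1$, its support is compact in $U$, and $\rho\ge1/16$ on $T$. Let $b=\rho^2z/m^2$. We use the identity $WD^2\psi=(\det W)\Id$, and the fact that $z\mapsto z/|z|^2$ is divergence free with derivative $(\Id-2z\otimes z/|z|^2)/|z|^2$. For $4\beta\le\alpha^2$ they give
\[
\dv(Wb)\ge\frac{\rho|z|_W^2+2\beta\rho^2\tr W}{m^2}-\frac{2\rho^2}{\alpha^2}\det W\,1_{\{|z|<\alpha\}}.
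\]
Also $|b|_W^2\le C\rho|z|_W^2/m^2$. Multiply by $f^2$, integrate by parts and absorb, to get
\[
\int_Tf^2\tr W\le C\En(f;U)+C\int_{U\cap\{|z|<\alpha\}}f^2\,dp\,ds .
\]
For small $\beta$, we have $|p|<2\alpha$ and $-4\alpha<s<0$ on the last set. This proves \eqref{eq:outer}. The symmetric estimate holds at $s_-$, with an interval $I_-\subset J_0$.

\smallskip\noindent\emph{Step 6: conclusion.}
Apply \eqref{eq:drain} with $\ell=y$ and $M=M_1=2A$. Take for $\eta$ the minimum of two linear ramps, truncated at $1$, that vanish at the ends of $J_k$. At the end near $s_j$, for $1\le j\le K$, the ramp has length $a_j$. At the end $s_\pm$ it occupies $I_\pm$. In each case $|\eta'|h\le C$. Together with \eqref{eq:fluxZ} and \eqref{eq:outer}, this bounds $\int_{Z_k}f^2\tr W$ by $C\NN(f;J_k)$, plus $C\En(f;A'B)$ when $k\in\{0,K\}$. Apply this bound and \eqref{eq:band} to $f-c_k$, and sum using \eqref{eq:stretch}. We obtain (a).
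\end{proof}

\subsection{A tree of partitions of unity}
A \emph{cell} is a nonempty set $S=\{q>0,\ \ell>0,\ \ell'>0\}$. Here $\ell$ and $\ell'$ are affine, possibly constant, and $q=1-|x|^2$ in some affine coordinates. Put
\[
\beta_S=-\log(q\ell\ell'),\qquad\gamma_S=D^2\beta_S,\qquad\nu_S=\tr(W\gamma_S).
\]
The \emph{Dikin ellipse} of radius $r<1$ at $x\in S$ is the ball of radius $r$ around $x$ for the quadratic form $\gamma_S(x)$. It lies in $S$, and on it $\gamma_S$ is within a factor $(1-r)^{-2}$ of $\gamma_S(x)$. This holds because $\beta_S$ is self-concordant \cite[Chapter 2]{NN}. Also $\nabla\beta_S\otimes\nabla\beta_S\le3\gamma_S$ and $\LL\beta_S=\nu_S$. An integration by parts gives Hardy's inequality
\begin{equation}\label{eq:hardy}
\int f^2\nu_S\le12\,\En(f),\qquad f\in H^1_0(S).
\end{equation}

We construct a tree $\TT$ of cells $S$ with weights $\kappa_S$, positive on $S$ and zero outside. The root is a disc, with $\kappa=q_+^4$. A child $I$ of $S$ has $\kappa_I=\chi_I\kappa_S$, where the functions $\chi_I$ form a partition of unity on $S$. Fix $\delta=1/(10A')$.

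If $S$ is in an even generation we use a Whitney partition. Take a maximal family of disjoint Dikin ellipses of radius $\delta/8$. The children of $S$ are the concentric ellipses $D=\{q_D>0\}$ of radius $\delta$. The ellipses $\frac12D$ cover $S$, and by a comparison of areas the ellipses $A'D$ have bounded overlap. Put $\chi_D=(q_D)_+^4/\sum_{D'}(q_{D'})_+^4$.

If $S$ is in an odd generation, it is an ellipse. Map it affinely onto $B$ and apply Lemma~\ref{lem:bands}. The children are the nonempty cells $Z_k$, defined by $q$, $1+\ell_k$ and $1-\ell_{k+1}$. We put
\[
\chi_{Z_k}=\sigma(\ell_k)\sigma(-\ell_{k+1}),\qquad\sigma(u)=\frac{(1+u)_+^4}{(1+u)_+^4+(1-u)_+^4}.
\]

For a node $S$ let
\[
\En_S(f)=\int\kappa_S|\nabla f|_W^2,\quad M_S(f)=\int\kappa_Sf^2\nu_S,\quad\|f\|_S^2=\En_S(f)+M_S(f).
\]
Let $\HH_S$ be the Hilbert space of all $f\in H^1_{\rm loc}(S)$ with finite norm. It contains the affine functions. Cutting off with functions of $\beta_S/N$, $N\to\infty$, shows that $C_c^\infty(S)$ is dense in it.

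\begin{Lemma}\label{lem:tree}
Every node $S$ has the following properties.
\begin{enumerate}[label={(P.\arabic*)},leftmargin=*]
\item\label{P1} The first two derivatives of $\log\kappa_S$ have norm at most $C$ with respect to $\gamma_S$.
\item\label{P2} If $I$ is $i$ generations below $S$, then $\gamma_S\le\min\{1,C4^{-i}\}\gamma_I$ on $I$. If $i\ge2$, then $I$ lies in a Dikin ellipse of $S$ of radius $\min\{\delta,C2^{-i}\}$.
\item\label{P3} The sum $\nu_S'=\sum_I\chi_I\nu_I$ over the children of $S$ satisfies $\nu_S'\le C\nu_J$ on each child $J$.
\item\label{P4} $\sum_I\|f\|_I^2\le C\|f\|_S^2$, where $I$ runs over the children of $S$.
\item\label{P5} If $S$ is in an even generation and $f\in\HH_S$, there are numbers $c_J$ with $\sum_JM_J(f-c_J)\le C\En_S(f)$, where $J$ runs over the grandchildren of $S$.
\end{enumerate}
\end{Lemma}
\begin{proof}
At a Whitney step $\gamma_D\ge\frac12\delta^{-2}\gamma_S$, and at the other step the form increases. This gives \ref{P2}. The first two derivatives of $\log\chi_I$ are bounded with respect to $\gamma_I$. By \ref{P2}, the contributions of the ancestors to $\log\kappa_S$ form a geometric series. This gives \ref{P1}.

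At a Whitney step we have $\chi_D\gamma_D\le C\gamma_S$, which gives \ref{P3} and \ref{P4}. Consider the other step. At a point $x\in Z_k\cap Z_{k+1}$ we have $|\ell_{k+1}|<1$. The function $1-\ell_{k+2}$ is positive on the $(k+1)$st band, so
\[
\frac{|d\ell_{k+2}|}{1-\ell_{k+2}(x)}\le|dt|+|d\ell_{k+1}|.
\]
Since $\sigma(u)\le C(1+u)^2$, it follows that $\chi_{Z_{k+1}}\gamma_{Z_{k+1}}\le C\gamma_{Z_k}$ at $x$. The same argument works for $Z_{k-1}$, and \ref{P3} follows.

For \ref{P4} at this step, let $f\in C_c^\infty(S)$ and $\phi=\sqrt{\kappa_S}f$. The function $\sqrt\sigma$ is Lipschitz. By \eqref{eq:hardy}, Lemma~\ref{lem:bands}(b) and \ref{P1},
\[
\sum_kM_{Z_k}(f)\le12\sum_k\En(\sqrt{\chi_{Z_k}}\,\phi)\le C\En(\phi)\le C\|f\|_S^2.
\]

For \ref{P5} fix a child $D$ of $S$. By \ref{P1}, $\kappa_S$ is comparable to a constant $\kappa$ on $A'D$. Take $c_k$ from Lemma~\ref{lem:bands}(a), and apply \eqref{eq:hardy} on $Z_k$ to $q_D^2\sqrt{\chi_{Z_k}}(f-c_k)$. We get $\sum_kM_{Z_k}(f-c_k)\le C\kappa\,\En(f;A'D)$. Now sum over $D$.
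\end{proof}

Let $\HH_j=\bigoplus_{S\in\TT_j}\HH_S$, with squared norm $\|f\|_j^2=\En(f)+M_j(f)$, where $\En$ and $M_j$ are the sums of the forms $\En_S$ and $M_S$. Restriction to children maps $\HH_j$ boundedly into $\HH_{j+1}$. It preserves $\En$, and $M_j\le M_{j+1}$.

Similarly, give families $b=(b_S)_{S\in\TT_j}$ of vector fields the norm $\|b\|^2=\sum\int\kappa_S|b_S|_W^2$. Restriction is an isometry for this norm. Let $\Pi_j$ be the orthogonal projection onto the families that are constant on each node of $\TT_j$.

\begin{Lemma}\label{lem:field}
If $S\in\TT_j$ and $f\in\HH_S$, then
\[
\|(\Id-\Pi_{j+i})(f\nabla\log\kappa_S)\|\le C2^{-i}\|f\|_S,\qquad i\ge0.
\]
\end{Lemma}
\begin{proof}
For $i\le3$ this follows from \ref{P1}. Otherwise, apply \ref{P5} in whichever of the generations $j+i-3$ and $j+i-2$ is even. By \ref{P2}, we obtain numbers $c_I$, for the descendants $I\in\TT_{j+i}$ of $S$, with $\sum\int\kappa_I|f-c_I|^2\nu_S\le C4^{-i}\|f\|_S^2$. Pick $x_I\in I$. By \ref{P1} and \ref{P2},
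\[
|f\nabla\log\kappa_S-c_I\nabla\log\kappa_S(x_I)|_W^2\le C\big(4^{-i}f^2+|f-c_I|^2\big)\nu_S
\]
on $I$. Integrating and summing gives the result.
\end{proof}

\subsection{Testing against affine functions}
For each node $S$, let $L_{S,1}$, $L_{S,2}$, $L_{S,3}$ be an orthonormal basis of the affine functions in $\HH_S$.

\begin{Proposition}\label{prop:frame}
Let $\xi$ and $\Phi$ be smooth, with $\Phi$ supported in the disc concentric to the root and of half its radius. Then
\[
\Big(\int\xi\Phi\Big)^2\le C\En(\Phi)\sum_{S\in\TT}\sum_{a=1}^3\Big(\int\xi\kappa_SL_{S,a}\Big)^2 .
\]
\end{Proposition}
\begin{proof}
Let $y_j$ be the part of the double sum that comes from $\TT_j$. The functional $\xi(f)=\sum_S\int\xi\kappa_Sf_S$ on $\HH_j$ is compatible with restriction. Let $u_j\in\HH_j$ represent it, and put
\[
U_j=\|u_j\|_j^2=\max_f\big(2\xi(f)-\|f\|_j^2\big),\qquad e_j=M_{j+1}(u_j).
\]
By \ref{P2} we have $U_j=O(4^{-j})$, with a constant depending on $\xi$ and $W$. So $\sum e_j<\infty$ by \ref{P4}. Using $u_j$ as a competitor for $U_{j+1}$ gives $U_j\le U_{j+1}+e_j$. If $\kappa$ is the weight of the root, then $\|\Phi/\kappa\|_0^2\le C\En(\Phi)$ by \eqref{eq:hardy}. Hence
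\[
\Big(\int\xi\Phi\Big)^2\le C\En(\Phi)U_0\le C\En(\Phi)\sum_je_j .
\]
It therefore suffices to find an absolute integer $N$ such that, for every $j$,
\begin{equation}\label{eq:rec}
e_j\le Cy_l+\tfrac14e_l,\quad\text{where $l\in\{j+N,j+N+1\}$ is even}.
\end{equation}
Indeed, each $l$ occurs at most twice, so summing gives $\sum e_j\le C\sum y_j$.

Define $v\in\HH_j$ by $\langle v,f\rangle_j=M_{j+1}(u_j,f)$. Then $\xi(v)=e_j$, and $\|v\|_j^2\le Ce_j$ by \ref{P4}. On $S\in\TT_j$ the function $v$ is locally in $H^2$, and
\[
\LL v=-\nabla\log\kappa_S\cdot W\nabla v+\nu_Sv-\nu_S'u_j .
\]
By \ref{P1}--\ref{P3},
\begin{equation}\label{eq:lap}
\sum_{J\in\TT_k}\int\kappa_J\frac{(\LL v)^2}{\nu_J}\le C4^{j-k}e_j,\qquad k>j.
\end{equation}
If $J\in\TT_k$, $\phi\in\HH_J$ and $L$ is affine, the density of $C_c^\infty(J)$ gives
\begin{equation}\label{eq:parts}
\En_J(\phi,v-L)=-\int\kappa_J\phi\,\big(\LL v+\nabla\log\kappa_J\cdot W\nabla(v-L)\big).
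\end{equation}

Put $X_k=\|(\Id-\Pi_k)\nabla v\|^2$, so that $X_k\le Ce_j$. Let $k>j$ be even. On each node of $\TT_k$, subtract from $v$ the linear function with gradient $\Pi_k\nabla v$, and apply \ref{P5}. We obtain a family $L$ of affine functions on $\TT_{k+2}$ such that $\phi=v-L$ satisfies
\begin{equation}\label{eq:approx}
\nabla\phi=(\Id-\Pi_k)\nabla v,\qquad\|\phi\|_{k+2}^2\le CX_k .
\end{equation}
Let $b=(\phi\nabla\log\kappa_J)_{J\in\TT_{k+2}}$. By \eqref{eq:parts} and \eqref{eq:lap},
\[
X_k\le|\langle\nabla\phi,b\rangle|+C(4^{j-k}e_jX_k)^{1/2}.
\]
Split $b$ by $\Pi_{k+i}$, where $i\ge2$. We have $\|\Pi_{k+i}\nabla\phi\|^2=X_k-X_{k+i}$ and $\|b\|^2\le CX_k$. So Lemma~\ref{lem:field} yields
\[
X_k^{1/2}\le C(X_k-X_{k+i})^{1/2}+C2^{-i}X_k^{1/2}+C(4^{j-k}e_j)^{1/2}.
\]
Fix a large even $i$. Then $X_{k+i}\le(1-c)X_k+C4^{j-k}e_j$. Hence $X_k\le\eta e_j$ for any prescribed $\eta>0$, as soon as $k-j$ is large in terms of $\eta$.

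Take $l$ as in \eqref{eq:rec} with $N$ large, and take $L$ from \eqref{eq:approx} with $k=l-2$. By \eqref{eq:parts} and \eqref{eq:lap},
\[
|\xi(v-L)|=|\langle u_l,v-L\rangle_l|\le CM_l(u_l)^{1/2}\big(X_k+4^{j-l}e_j\big)^{1/2}\le\tfrac14(e_le_j)^{1/2}.
\]
With $N$ now fixed, \ref{P4} gives $\|L\|_l^2\le Ce_j$, so $|\xi(L)|\le C(y_le_j)^{1/2}$. Since $e_j=\xi(L)+\xi(v-L)$, we obtain \eqref{eq:rec}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Take the root large enough, and put $\Delta=\EE|F_\eps|_{W^{-1}}$. Fix $a$ and a finite set of nodes. For $S$ in this set put
\begin{gather*}
b_S=\nabla L_{S,a}+L_{S,a}\nabla\log\kappa_S,\\
\theta_S(\eps)=\int\kappa_SF_\eps\cdot b_S=\sum_j\eps_j\int\xi_j\kappa_SL_{S,a},
\end{gather*}
and $x_S^2=\EE\theta_S^2$. Put $x_S=0$ for the other nodes. By Proposition~\ref{prop:frame}, it suffices to prove that $X=\sum x_S^2\le C\int\Delta^2$.

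Let $H_I$ be $\Rea^2$ with the squared norm $\int\kappa_I|\cdot|_W^2$, and let the maps $R$ be the identity. Then $\VV_j$ is the range of $\Pi_j$. For $S\in\TT_j$ we have $\Pi_jb_S=0$, because $\int W\nabla(\kappa_SL_{S,a})=0$. By Lemma~\ref{lem:field}, for a small absolute $c$ the vectors
\[
d_{S,i}=c\operatorname{sgn}(\theta_S(\eps))\,x_S(\Pi_{j+i}-\Pi_{j+i-1})b_S
\]
form an atom, with numbers $r_{S,I}$ that do not depend on $\eps$. Lemma~\ref{lem:stop} gives sets $\RR(\eps)$ and vectors $a_I(\eps)\in3\Lambda K(P_I)$.

Let $v_{I,1}$, $v_{I,2}$ be the images under $P_I^{1/2}$ of an orthonormal basis of $H_I$. Pointwise,
\[
\EE|F_\eps\cdot a_I(\eps)|\le3\Lambda\Delta\big(|v_{I,1}|_W^2+|v_{I,2}|_W^2\big)^{1/2}.
\]
Therefore, for every generation $l$,
\[
\EE\sum_{I\in\TT_l}\int\kappa_IF_\eps\cdot a_I(\eps)\le3\Lambda\|\Delta\|_2\Big(\sum_{I\in\TT_l}\tr P_I\Big)^{1/2}\le6\Lambda\|\Delta\|_2X^{1/2}.
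\]
As $l\to\infty$, the left side tends to $c\,\EE\sum_{S\notin\RR(\eps)}x_S|\theta_S|$. Khintchine's inequality gives $\EE\sum_Sx_S|\theta_S|\ge X/2$. The Cauchy--Schwarz inequality gives $\EE\sum_{S\in\RR(\eps)}x_S|\theta_S|\le CX/\Lambda$. Choosing $\Lambda=4C$ completes the proof.
\end{proof}

\section{Applications to graphs with an excluded minor}\label{sec:minor}\noindent
We now combine Theorems~\ref{thm:sums}, \ref{thm:annuli} and \ref{thm:planar}, and then return to free spaces.

\begin{Theorem}\label{thm:minor}
For every $m$ there is $C(m)$ such that $\lambda(G)\le C(m)$ whenever $G$ has no $K_m$ minor.
\end{Theorem}
\begin{proof}
Adhesion sets are cliques of the torsos. So by \ref{F:RS} and Theorem~\ref{thm:sums}, it suffices to bound $\lambda$ on $k$-almost embeddable graphs. These graphs exclude a fixed minor, so Theorem~\ref{thm:annuli} applies to them. In each step below we may take $G$ connected, fix lengths, and fix a $1$-Lipschitz map $\Phi$.

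\smallskip\noindent\emph{Surfaces.}
We use induction on the Euler genus. If all cycles of $G$ are contractible, then $G$ is planar. Otherwise let $A$ be a shortest noncontractible cycle. It is isometrically embedded in $G$. Indeed, a shortcut would form a shorter noncontractible closed walk with one of the two arcs. So $\Phi|_A$ has a $C$-Lipschitz lifting by Theorem~\ref{thm:planar}. Cutting the surface along $A$ and capping the holes shows that each component of $G-A$ embeds in a surface of smaller Euler genus. Theorem~\ref{thm:annuli} completes the induction.

\smallskip\noindent\emph{Vortices.}
Suppose that there are no apices. Before passing to a component and fixing lengths, add to $G_0$ the edges $u_ju_{j+1}$ along each disc, and make each bag $B_j$ a clique. We may assume that some vortex is nonempty. Let $A$ be the set of all vertices of the vortices, and let $T=A\cap V(G_0)$. Every component of $G_0$ meets $T$. Apply \ref{F:ret} in each of them to obtain a random retraction $r\colon V(G_0)\to T$, and extend it by the identity on $A$. Contracting the fibres of $r$ gives a minor $H_r$ of $G_0$ with vertex set $T$.

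We claim that $H_r'=H_r\cup G_1\cup\dots\cup G_k$ has treewidth bounded in terms of $k$. For each vortex, add to $H_r$ a vertex adjacent to all its $u_j$. The resulting graph has Euler genus at most $k$, since the new vertices can be placed in the discs. It is dominated by at most $k$ vertices, so its components have diameter less than $3k$. By \ref{F:tw}, $H_r$ has a tree decomposition of bounded width. Replace each $u_j$ by $B_j$ in its bags. Since $u_j$ and $u_{j+1}$ are adjacent in $H_r$, this is a tree decomposition of $H_r'$, which proves the claim.

By Theorem~\ref{thm:sums}, $\Phi|_A$ has a lifting $g_r$ with $\|dg_r\|_\infty\le C(k)|d\Phi|$ on the edges of $H_r'$. By \ref{F:ret}, the average over $r$ of $g_r\circ r$ is Lipschitz on $G$, with a constant depending only on $k$. On $A$ it is a lifting of $\Phi$. As $G-A\subset G_0$, Theorem~\ref{thm:annuli} and the previous step bound $\lambda(G)$.

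\smallskip\noindent\emph{Apices.}
Delete them one at a time, applying Theorem~\ref{thm:annuli} with $A$ a single vertex.
\end{proof}

\begin{Corollary}\label{cor:spaces}
Let $M$ be a metric space each of whose finite subsets embeds isometrically in a weighted graph with no $K_m$ minor. Then
\[
\Big(\sum_j\|\mu_j\|^2\Big)^{1/2}\le C(m)\,\EE\Big\|\sum_j\eps_j\mu_j\Big\|,\qquad\mu_1,\dots,\mu_n\in\F(M).
\]
Moreover, $\pi_1(T)\le C(m)\|T\|$ for every operator $T\colon\F(M)\to\ell_2$.
\end{Corollary}
\begin{proof}
Finitely supported elements are dense, and free spaces over subsets are subspaces. Operators into $\ell_2$ extend from these subspaces by \ref{F:ret}. So we may assume that $M=G$ is a weighted graph with no $K_m$ minor.

Choose $1$-Lipschitz functions $f_j$ with $\langle f_j,\mu_j\rangle=\|\mu_j\|$, and a unit vector $(a_j)\in\ell_2^n$. The map $\Phi=(a_jf_j)_j$ is $1$-Lipschitz. By Lemma~\ref{lem:dual}(ii) and \eqref{eq:LP}, $\sum a_j\|\mu_j\|\le\lambda(G)\,\EE\|\sum\eps_j\mu_j\|$. This proves the first assertion.

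An operator $T\colon\F(G)\to\ell_2^n$ is the linearization of a $\|T\|$-Lipschitz map. Linearizing a lifting gives $T=Q\tilde T$ with $\|\tilde T\|\le\lambda(G)\|T\|$. As $\pi_2(Q)\le1$, we get $\pi_2(T)\le\lambda(G)\|T\|$. By a theorem of Maurey \cite[Corollary 11.16]{DJT}, $2$-summing operators on a space of cotype $2$ are $1$-summing, with a constant that depends only on the cotype constant.
\end{proof}

\begin{Corollary}\label{cor:dichotomy}
Let $\mathcal G$ be a minor-closed class of graphs. Consider the spaces $\F(G)$, where $G$ runs over the connected members of $\mathcal G$ with arbitrary edge lengths. The following are equivalent.
\begin{enumerate}[label={(\roman*)},leftmargin=*,widest=iii]
\item $\mathcal G$ omits some graph.
\item These spaces have cotype $2$ with a uniform constant.
\item They do not contain the spaces $\ell_\infty^n$ uniformly.
\item There is $C$ such that $\pi_1(T)\le C\|T\|$ for all operators $T$ from these spaces into $\ell_2$.
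\end{enumerate}
\end{Corollary}
\begin{proof}
Corollary~\ref{cor:spaces} shows that (i) implies the other statements. If (i) fails, every finite metric space occurs, as a weighted complete graph. For a finite-dimensional space $X$, the canonical quotient map $\F(X)\to X$ has a linear isometric right inverse \cite{GK}. After a small perturbation, it takes values in the free space over a finite subset of $X$. The choice $X=\ell_\infty^n$ contradicts (ii) and (iii). The choice $X=\ell_2^n$ contradicts (iv), since $\pi_1(\Id_X)\ge\sqrt n$.
\end{proof}

\begin{Corollary}\label{cor:plane}
Let $M$ be the Euclidean plane, a closed connected Riemannian surface, or a subset of one of these. Then $\F(M)$ and $\mathrm{Lip}_0(M)^*$ have cotype $2$, and every operator from $\F(M)$ into $\ell_2$ is absolutely summing. The constants depend only on the genus. In particular, finite metric spaces do not embed in the Wasserstein-$1$ space over $M$ with uniformly bounded distortion.
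\end{Corollary}
\begin{proof}
Join each pair of points of a finite set by a minimizing geodesic, and add the crossing points as vertices. This embeds the set isometrically in a weighted graph drawn on the surface, so Corollary~\ref{cor:spaces} applies. Cotype passes to the bidual $\mathrm{Lip}_0(M)^*$. The Wasserstein-$1$ space embeds isometrically in $\F(M)$. A Banach space of finite cotype does not contain all finite metric spaces with bounded distortion; see \cite[Section 1]{ANN}.
\end{proof}

\section{Open problems}\noindent
Our constants come from the structure theorem and are very large.
\begin{Question}
Is $\lambda(G)$ bounded by a polynomial in $m$ when $G$ has no $K_m$ minor?
\end{Question}

Theorem~\ref{thm:planar} allows arbitrary edge lengths, and such graphs need not be doubling. We do not know whether their free spaces already occur over the Euclidean plane.
\begin{Question}
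Do the free spaces over weighted planar graphs embed into $\F(\Rea^2)$ with uniformly bounded distortion?
\end{Question}

The decompositions in \cite{AACD} also work for the free $p$-spaces with $p<1$, whereas our proof depends on duality.
\begin{Question}
Let $0<p<1$. Do the spaces $\F_p(G)$, for weighted graphs $G$ with no $K_m$ minor, have finite cotype with a constant that depends only on $p$ and $m$?
\end{Question}

\end{document}
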